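\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\newcommand{\subsec}[1]{\par\medskip\refstepcounter{equation}\noindent
  \textbf{\theequation\quad #1.}\ }

\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\hh}{\hat h}
\newcommand{\cK}{\overline K}

\title{Norm coherence and the dynamical Lehmer problem in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

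\begin{document}

\begin{abstract}
We carry norm coherence over from coordinates on formal groups to zero-cycles on projective space, and use it to bound canonical heights from below. For an endomorphism of $\BP^N$ over a number field which lifts Frobenius at one prime, we show that every wandering point of degree $D$ has canonical height at least $D^{-1-o(1)}$. This proves the dynamical Lehmer conjecture up to $\epsilon$ for such maps in every dimension. For points unramified at that prime we obtain the sharp exponent $1/g$, where $g$ is the dimension of the orbit closure. Both bounds apply to N\'eron--Tate heights on any abelian variety with one supersingular prime.
\end{abstract}

\maketitle

\section{Introduction}

\subsec{Dynamical motivations and statement of results}
Let $K$ be a number field and let $f\colon\BP^N\to\BP^N$ be a morphism over $K$ given by forms of degree $d\ge2$. The canonical height $\hh_f(P)=\lim d^{-k}h(f^k(P))$ of a point $P\in\BP^N(\cK)$ is zero if the orbit of $P$ is finite, and positive otherwise \cite{CS}. In the second case $P$ is called \emph{wandering}. The dynamical Lehmer conjecture \cite[Conjecture 16.2]{Trends} predicts a constant $c>0$ such that
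\begin{equation}\label{lehmer}
\hh_f(P)\ge c/D,\qquad D=[K(P):K],
\end{equation}
for all wandering $P$. For $z\mapsto z^2$ this is Lehmer's problem, and Dobrowolski \cite{Dob} proved it with $D^{1+\epsilon}$ in place of $D$. We are concerned with a bound of that strength when $N$ is arbitrary and $f$ has no group law behind it.

Our tool comes from formal groups. Extending work of Ando \cite{Ando}, Zhu \cite{Zhu} showed that a coordinate on a formal group of finite height over an algebraic extension of $\mathbb F_p$ has exactly one lift to the universal deformation which is compatible with norms along lifts of Frobenius. He calls this lift \emph{norm-coherent}. It is found by successive approximation, each step gaining a power of the maximal ideal. The same holds for zero-cycles on $\BP^N$, with pushforward in the role of the norm (Proposition \ref{prop:nc}). If $f$ lifts Frobenius at $\fp$, the Galois orbits of $P,f(P),f^2(P),\dots$ therefore converge $\fp$-adically to a single norm-coherent zero-cycle. The product formula limits how closely points of small height can crowd together, and this bounds $\hh_f(P)$ from below.

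\begin{defn}
Let $\fp$ be a prime of $K$ with residue field $\kappa$ of characteristic $p$. We say that $f$ is \emph{of Frobenius type at $\fp$} if $d$ is a power of $p$ and $f=[F_0:\dots:F_N]$, where the $F_i$ are $\fp$-integral forms with
\[
F_i\equiv\sum_j a_{ij}X_j^{\,d}\pmod\fp,\qquad (a_{ij})\in\mathrm{GL}_{N+1}(\kappa).
\]
\end{defn}

An example is $[X_0^2+2G_0:\dots:X_N^2+2G_N]$, for arbitrary quadratic forms $G_i$ over $\BZ$. The condition is $\fp$-adically open, so these maps are Zariski dense among the endomorphisms of any prime power degree.

\begin{thm}[cf.~Proposition \ref{prop:one}]\label{thm:one}
Let $f$ be of Frobenius type at some prime of $K$. There is a constant $C$ such that every wandering point $P\in\BP^N(\cK)$ of degree $D$ over $K$ satisfies
\[
\hh_f(P)\ge\frac1D\exp\big(-C(\log3D)^{N/(N+1)}\big).
\]
In particular, $\hh_f(P)\ge c_\epsilon D^{-1-\epsilon}$ for every $\epsilon>0$.
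\end{thm}

On tori and abelian varieties one expects a better exponent for points in general position \cite{AD,DH}. We prove a dynamical counterpart.

\begin{thm}[cf.~Proposition \ref{prop:two}]\label{thm:two}
Let $f$ be of Frobenius type at $\fp$. There is a constant $C$ with the following property. Let $P$ be a wandering point of degree $D$, let $g$ be the dimension of the Zariski closure of its orbit, and let $e$ be the largest ramification index of $K(P)/K$ above $\fp$. Then
\[
\hh_f(P)\ge\frac1{e\,D^{1/g}}\exp\big(-C(\log3D)^{N/(N+1)}\big).
\]
In particular, \eqref{lehmer} holds for all points unramified at $\fp$ whose orbit does not lie on a finite union of curves.
\end{thm}

Both exponents are sharp. To see this, take the $p$-th power map and the points $[1:\ell_1^{1/j}:\dots:\ell_g^{1/j}:1:\dots:1]$, where the $\ell_i\ne p$ are distinct primes and $p\nmid j$.

\begin{rmk}
The closest earlier results are in dimension one. Habegger and Schmidt \cite{HS} adapted a method of Dimitrov \cite{Dim} to obtain $c/D^2$ for certain postcritically finite polynomials $z^p+c_0$; see also \cite{HS2}. Mello \cite{Mello1} recently reached the exponent $1+o(1)$ for monic polynomials in one variable which lift Frobenius. (His Theorem A assumes that no finite critical point is periodic.) The discovery that one prime suffices for this exponent is thus his. For $N\ge2$ we know of no earlier bound polynomial in $D$ for maps of Frobenius type, apart from those built from algebraic groups or from maps in one variable.
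\end{rmk}

\begin{rmk}
We do not prove \eqref{lehmer} in full. Since $z\mapsto z^2$ is of Frobenius type, removing the exponential factor from Theorem \ref{thm:one} would solve Lehmer's problem. The method says nothing about maps unrelated to a lift of Frobenius, and we do not know whether the factor $e$ can be removed from Theorem \ref{thm:two}.
\end{rmk}

\subsec{Arithmetic motivations and statement of results}
Let $A/K$ be an abelian variety of dimension $n$, and let $\hh$ be the N\'eron--Tate height of a symmetric ample line bundle. David and Hindry \cite{DH} conjectured that $\hh(P)\ge cD^{-1/g}$ for nontorsion $P$, where $g$ is the dimension of the smallest algebraic subgroup containing $P$. With complex multiplication this is known up to a power of $\log D$ \cite{DH,Rat}. For general $A$ one has Masser's bound $cD^{-2n-1}(\log 2D)^{-2n}$ (see \cite[\S1]{Looper}). Mello \cite{Mello2} obtained $D^{-1-o(1)}$ for elliptic curves with a supersingular prime. The theorems above give this in all dimensions.

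\begin{thm}[cf.~Corollary \ref{cor}]\label{thm:ab}
Suppose that $A$ has potentially good supersingular reduction at one prime $\fp$. For every $\epsilon>0$ there is $c_\epsilon>0$ such that every nontorsion $P\in A(\cK)$ satisfies
\[
\hh(P)\ge c_\epsilon\max\big(D^{-1-\epsilon},\ e^{-1}D^{-1/g-\epsilon}\big),
\]
with $D$ and $e$ as in Theorem \ref{thm:two}.
\end{thm}

\subsec{Outline of the paper}
In \S\ref{sec:general} we collect facts about heights and Hilbert functions. In \S\ref{sec:nc} we construct norm-coherent zero-cycles and estimate the rate of convergence to them.

\S\ref{sec:forms} counts the conditions needed to make a form $\fp$-adically small on a finite set. \S\ref{sec:small} shows that, for points of small height, this count controls the number of conditions needed to make a form vanish.

We prove Theorem \ref{thm:one} in \S\ref{sec:one}. There are two difficulties: highly ramified conjugates approach the norm-coherent limit only after a long delay, and the degree of $f^k(P)$ may drop as $k$ grows. Lemma \ref{lem:key} plays one against the other. We prove Theorem \ref{thm:two} in \S\ref{sec:two} and Theorem \ref{thm:ab} in \S\ref{sec:ab}.

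\subsec{Attributions}
Besides \cite{Ando,Zhu} and \cite{Mello1,Mello2}, several ingredients have precedents. The contracting property of norms along a lift of Frobenius goes back to Coleman \cite{Col}. The periodic lifts in Proposition \ref{prop:nc} are the familiar Teichm\"uller points; see \cite{Xie} for their use in dynamics. The basis in \eqref{subsec:basis} is Baker's \cite{Baker} when $N=1$, and Looper \cite{Looper} constructed such bases in general. Determinants were applied to Lehmer's problem by Cantor and Straus \cite{CSt}. Treating small and large ramification separately is a theme of \cite{AZ}. In \S\ref{sec:two}, the descent on dimension is in the spirit of \cite{AD}, and the use of two-sided bounds for Hilbert functions follows Amoroso and Viada \cite{AV}.

\subsec{Conventions}
We fix an embedding $\cK\subset\cK_\fp$ and write $X=(X_0,\dots,X_N)$. A \emph{form} is a homogeneous polynomial in $X$. A \emph{zero-cycle} over a field means a finite Galois-stable set of geometric points of $\BP^N$, without multiplicities. Constants, including those implied by $\ll$ and $O(\cdot)$, depend only on $f$, $K$, and $\fp$.

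\section{General notions}\label{sec:general}

\subsec{Local canonical heights}\label{subsec:local}
For a place $u$ of $K$, let $|\cdot|_u$ be the absolute value on $\cK_u$ extending the usual one on $\BQ_u$. Let $\|\cdot\|_u$ be the maximum norm, and put $n_u=[K_u:\BQ_u]/[K:\BQ]$. Write $F=(F_0,\dots,F_N)$, and write $F^{(j)}$ for its $j$-th iterate. For $x\in\cK_u^{N+1}\smallsetminus\{0\}$ set
\[
\Gamma_u(x)=\lim_{j\to\infty}d^{-j}\log\|F^{(j)}(x)\|_u.
\]
We use the following standard properties \cite{CS,KS}. One has $\Gamma_u(F(x))=d\,\Gamma_u(x)$ and $\Gamma_u(cx)=\Gamma_u(x)+\log|c|_u$. There are constants $c_u$ with
\[
\big|\Gamma_u(x)-\log\|x\|_u\big|\le c_u.
\]
We may take $c_u=0$ at each finite place where $F$ is integral and its reduction has no nontrivial zero, hence at almost all places. If $P$ is represented by $x\in L^{N+1}$ with $L/K$ finite, then
\begin{equation}\label{height}
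\hh_f(P)=\frac1{[L:K]}\sum_u n_u\sum_{\sigma\colon L\to\cK_u}\Gamma_u(\sigma x),
\end{equation}
where $\sigma$ runs over the $K$-embeddings. The height is Galois invariant, and $\hh_f(f(P))=d\,\hh_f(P)$.

\subsec{Hilbert functions}
For a homogeneous ideal $\fa\subset k[X]$ over a field $k$, put $H(\fa,n)=\dim_k(k[X]/\fa)_n$. For a reduced closed subscheme $S\subset\BP^N$ in characteristic zero, with ideal $I(S)$, put $H(S,n)=H(I(S),n)$. This is nondecreasing in $n$ and unchanged by extension of the base field. If $S$ is a zero-cycle, $H(S,n)$ is the rank of evaluation on $S$ of the forms of degree $n$. It is then at most $|S|$, with equality for $n\ge|S|-1$.

\begin{lem}\label{lem:power}
For every homogeneous ideal $\fa\subset k[X]$ and every integer $m\ge1$,
\[
H(\fa^m,n)\le(N+1)\,m^N\max_{0\le i\le n/m}H(\fa,i).
\]
\end{lem}

\begin{proof}
Fix a monomial order. The Hilbert function of an ideal counts the monomials outside its initial ideal. Suppose that $X^\alpha$ has degree $n$ and is outside the initial ideal of $\fa^m$. Write $\alpha=m\beta+r$ with $0\le r_i<m$. Then $X^\beta$ is outside the initial ideal of $\fa$. Its degree lies in the interval $(n/m-N-1,\,n/m]$, which contains $N+1$ integers. Finally, $\alpha$ is determined by $\beta$ and $r_1,\dots,r_N$, since its degree is $n$.
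\end{proof}

Taking $m=2$ and using $I(S)^2\subset I(S)$, we get
\begin{equation}\label{double}
H(S,2n)\le(N+1)\,2^NH(S,n).
\end{equation}

\subsec{Bounds of Chardin and Philippon}
The following are needed only in \S\ref{sec:two}. Let $W\subset\BP^N$ be a nonempty reduced closed subscheme of pure dimension $\gamma$ over $\cK$. For $s\ge1$,
\begin{equation}\label{chardin}
\binom{s+\gamma}{\gamma}\le H(W,s)\le\deg W\cdot\binom{s+\gamma}{\gamma}.
\end{equation}
The first inequality comes from a finite linear projection onto $\BP^\gamma$, and the second is the main theorem of \cite{Chardin}.

Suppose further that there is a set of forms of degree at most $t$ such that every irreducible component of $W$ is an irreducible component of their common zero locus. Put $t'=(N-\gamma)(t-1)$. Then by \cite[Corollaire 3]{CP}, for $s>t'$,
\begin{equation}\label{cp}
H(W,s)\ge\deg W\cdot\binom{s-t'+\gamma}{\gamma}.
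\end{equation}

\section{Norm-coherent zero-cycles}\label{sec:nc}

\subsec{Set-up}\label{subsec:setup}
Let $f$ be of Frobenius type at $\fp$. Let $\CO$ be the valuation ring of $K_\fp$, let $\pi\in K$ be a uniformizer, and let $v$ be the valuation on $\cK_\fp$ with $v(\pi)=1$.

Choose $j\ge1$ so that $d^j$ is a power of $|\kappa|$. The reduction of $F^{(j)}$ is then $(X_i)\mapsto(X_i^{d^j})$ followed by an element of the finite group $\mathrm{GL}_{N+1}(\kappa)$, and these two maps commute. A further iterate therefore has trivial matrix. Passing to an iterate changes neither $\hh_f$ nor the dimension of an orbit closure. So through \S\ref{sec:two} we assume that
\begin{equation}\label{frob}
F_i\equiv X_i^{\,q}\pmod\pi,\qquad\text{where $q=d$ is a power of $|\kappa|$.}
\end{equation}
It follows that
\begin{equation}\label{frob'}
G\circ F^{(k)}\equiv G^{\,q^k}\pmod\pi\qquad\text{for all }G\in\CO[X].
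\end{equation}
We abbreviate $\hh_f$ to $\hh$.

\subsec{Congruences between points}
A vector in $\cK_\fp^{N+1}$ is \emph{primitive} if the least valuation of its entries is $0$. Every $x\in\BP^N(\cK_\fp)$ has a primitive representative, unique up to a unit, and hence a reduction $\bar x\in\BP^N(\bar\kappa)$. We write $e(x)$ for the ramification index of $K_\fp(x)/K_\fp$.

For real $\lambda>0$, write $x\sim_\lambda y$ if $x$ and $y$ have primitive representatives whose difference has all entries of valuation at least $\lambda$. This is an equivalence relation. It can be tested on representatives in which a common unit coordinate is scaled to $1$.

\begin{lem}\label{lem:contract}
If $x\sim_\lambda y$, then $f(x)\sim_{\lambda'}f(y)$ with $\lambda'=\min(q\lambda,\lambda+1)$. In particular, $\lambda'=\lambda+1$ when $\lambda\ge1$.
\end{lem}

\begin{proof}
Write $F_i=X_i^q+\pi G_i$ with $G_i\in\CO[X]$. Then $F$ preserves primitive vectors. Take congruent primitive representatives of $x$ and $y$. The binomial theorem gives $v(x_i^q-y_i^q)\ge\min(q\lambda,\lambda+v(p))$, and $v(\pi G_i(x)-\pi G_i(y))\ge\lambda+1$.
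\end{proof}

\subsec{Definition of norm coherence}
When $N=1$, the pushforward along $f$ of the divisor of a form is the divisor of the norm of that form along $f$. A divisor is thus fixed by pushforward exactly when its equation is fixed by the norm, up to a scalar. This suggests the following analogue of the condition in \cite{Zhu}.

\begin{defn}
A zero-cycle $Z$ over $K_\fp$ is \emph{norm-coherent} if $f_*Z=Z$, that is, if $f$ permutes $Z$.
\end{defn}

By \eqref{frob}, $f$ acts on $\BP^N(\bar\kappa)$ as an element $\phi$ of $\mathrm{Gal}(\bar\kappa/\kappa)$. The condition therefore always holds on the special fiber: for every zero-cycle $Z$ over $K_\fp$,
\begin{equation}\label{samered}
\overline{f^k(Z)}=\overline Z\qquad\text{for all }k\ge0.
\end{equation}

\begin{prop}[{cf.~\cite[\S7]{Zhu}}]\label{prop:nc}\leavevmode
\begin{enumerate}
\item[(i)] Every $\xi\in\BP^N(\bar\kappa)$ has a unique $f$-periodic lift $\tau(\xi)\in\BP^N(\cK_\fp)$. This lift is unramified.
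\item[(ii)] If $\Xi$ is a zero-cycle over $\kappa$, then $\tau(\Xi)$ is the unique norm-coherent zero-cycle with reduction $\Xi$.
\item[(iii)] Let $x\in\BP^N(\cK_\fp)$, and let $k,M$ be positive integers with $q^{k-M}\ge e(x)$. Then $f^k(x)\sim_M\tau\big(\overline{f^k(x)}\big)$.
\end{enumerate}
\end{prop}

\begin{proof}
For existence in (i), lift $\xi$ to a point $x$ over a finite unramified extension, and choose $r\ge1$ with $\phi^r\xi=\xi$. Then $x\sim_1f^r(x)$. Lemma \ref{lem:contract} gives $f^{jr}(x)\sim_{1+jr}f^{(j+1)r}(x)$ for all $j\ge0$. So the points $f^{jr}(x)$ converge, over the same extension, to a lift of $\xi$ fixed by $f^r$.

For uniqueness, any two lifts satisfy $y\sim_\lambda y'$ for some $\lambda>0$. If both are periodic, we apply Lemma \ref{lem:contract} along multiples of a common period. This gives $y\sim_\lambda y'$ for arbitrarily large $\lambda$, so $y=y'$.

By uniqueness, $\tau$ is Galois equivariant and $f\circ\tau=\tau\circ\phi$. Hence $\tau(\Xi)$ is a norm-coherent zero-cycle. Every norm-coherent zero-cycle consists of periodic points, so (ii) follows.

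For (iii), both $x$ and $\tau(\bar x)$ are defined over a field with value group $e(x)^{-1}\BZ$. Thus $x\sim_{1/e(x)}\tau(\bar x)$. By Lemma \ref{lem:contract}, their $j$-th iterates are congruent at level $\min(q^j/e(x),1)$. This level equals $1$ for $j=k-M$, and each of the remaining $M$ steps adds $1$ to it.
\end{proof}

\section{Forms that are small on a finite set}\label{sec:forms}

\subsec{The numbers $\mu_n(S,\lambda)$}
Let $S\subset\BP^N(\cK_\fp)$ be finite and let $\lambda>0$. For a form $G\in\CO[X]$, we compute $v(G(x))$ on a primitive representative of $x$. The forms with $v(G(x))\ge\lambda$ for all $x\in S$ are the homogeneous elements of an ideal $J(S,\lambda)\subset\CO[X]$. Write $\bar J(S,\lambda)$ for its image in $\kappa[X]$, and put
\[
\mu_n(S,\lambda)=\max_{0\le i\le n}H\big(\bar J(S,\lambda),i\big).
\]
By Nakayama's lemma, $H(\bar J(S,\lambda),i)$ is the least number of generators of the $\CO$-module $(\CO[X]/J(S,\lambda))_i$. Since $\CO$ is a discrete valuation ring, the least number of generators of a finitely generated module does not increase on passing to submodules or quotients.

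\begin{prop}\label{prop:mu}\leavevmode
\begin{enumerate}
\item[(i)] $\mu_n(S\cup S',\lambda)\le\mu_n(S,\lambda)+\mu_n(S',\lambda)$.
\item[(ii)] $\mu_n(S,m\lambda)\le(N+1)\,m^N\mu_n(S,\lambda)$ for every integer $m\ge1$.
\item[(iii)] Let $Z$ be a zero-cycle over $K_\fp$. If each $x\in S$ satisfies $x\sim_\lambda z$ for some $z\in Z$, then $\mu_n(S,\lambda)\le H(Z,n)$.
\item[(iv)] Let $\Omega$ be the Galois orbit over $K_\fp$ of a point $x$, and let $a\ge0$. If $S\subset\bigcup_{k\ge a}f^k(\Omega)$, then
\[
\mu_n(S,1)\le\frac{|\Omega|}{e(x)}\left\lceil\frac{e(x)}{q^a}\right\rceil.
\]
\end{enumerate}
\end{prop}

\begin{proof}
For (i), the quotient by $J(S\cup S',\lambda)=J(S,\lambda)\cap J(S',\lambda)$ embeds in the direct sum of the two quotients.

For (ii), we have $\bar J(S,\lambda)^m\subset\bar J(S,m\lambda)$, and Lemma \ref{lem:power} applies.

For (iii), every form in $\CO[X]$ that vanishes on $Z$ lies in $J(S,\lambda)$. In degree $i\le n$, the quotient by these forms is free of rank $H(Z,i)\le H(Z,n)$.

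For (iv), put $E=K_\fp(x)$ and choose a primitive representative of $x$ over $E$. Evaluation gives an $\CO$-linear map
\[
\CO[X]_i\longrightarrow\CO_E\big/\{y:v(y)\ge q^{-a}\}.
\]
The residue degree of $E$ is $|\Omega|/e(x)$, so the length of the target over $\CO$ is the asserted bound. It remains to see that the kernel lies in $J(S,1)$. A form $G$ in the kernel has $v(G(x'))\ge q^{-a}$ for all $x'\in\Omega$. By \eqref{frob'} we then have $v(G(f^k(x')))\ge1$ for all $k\ge a$.
\end{proof}

\section{Zero-cycles of small height}\label{sec:small}

\subsec{A basis adapted to $f$}\label{subsec:basis}
Let $\alpha=(\alpha_0,\dots,\alpha_N)$ be a multi-index of degree $n\ge1$. Expand $\alpha_i=\sum_j\alpha_{ij}q^j$ with $0\le\alpha_{ij}<q$, and put
\[
B_\alpha=\prod_{i,j}\big(F^{(j)}_i\big)^{\alpha_{ij}}.
\]
This is a $\fp$-integral form of degree $n$, and $B_\alpha\equiv X^\alpha$ modulo $\pi$ by \eqref{frob}. Hence the $B_\alpha$ are a basis of $K[X]_n$.

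The product has at most $\ell(n)=(N+1)(q-1)(1+\log_qn)$ factors, counted with multiplicity. By \eqref{subsec:local}, each factor satisfies $\log|F_i^{(j)}(x)|_u\le q^j\Gamma_u(x)+c_u$. Therefore, at every place $u$,
\begin{equation}\label{basisbound}
\log|B_\alpha(x)|_u\le n\,\Gamma_u(x)+\ell(n)\,c_u.
\end{equation}

\begin{prop}\label{prop:small}
There is a constant $C_0>0$ with the following property. Let $n\ge2$ and $T\ge C_0\log n$. Let $S$ be a zero-cycle over $K$ all of whose points have $\hh\le1/n$. Then
\[
H(S,n)\le2\,\mu_n(S,T).
\]
\end{prop}

\begin{proof}
Put $r=H(S,n)$ and suppose that $r>2\mu_n(S,T)$. Choose representatives $x_1,\dots,x_r\in L^{N+1}$ of points of $S$, with $L/K$ finite, and members $B_1,\dots,B_r$ of the basis above, such that
\[
\Delta=\det\big(B_i(x_j)\big)\ne0.
\]
For a place $u$ and a $K$-embedding $\sigma\colon L\to\cK_u$, put
\[
\Phi(u,\sigma)=\log|\sigma\Delta|_u-n\sum_{j}\Gamma_u(\sigma x_j).
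\]
The product formula and \eqref{height} give
\begin{equation}\label{product}
\frac1{[L:K]}\sum_un_u\sum_\sigma\Phi(u,\sigma)=-n\sum_j\hh(x_j)\ge-r.
\end{equation}
By \eqref{basisbound}, $\Phi(u,\sigma)\le r\ell(n)c_u$ at finite places. At infinite places the same bound holds with an extra term $\log r!$. This term is at most $rN\log(n+1)$, because $r\le(n+1)^N$.

At $u=\fp$ there is a better bound. The vectors $\sigma x_j$ again represent points of $S$, since $S$ is Galois stable. Rescaling them does not change $\Phi(\fp,\sigma)$, so we may take them primitive. Then $\Gamma_\fp(\sigma x_j)=0$.

Lift a basis of $\bar J(S,T)_n$ to $J(S,T)_n$, and complete it to an $\CO$-basis of $\CO[X]_n$. All but at most $\mu_n(S,T)<r/2$ members of this basis lie in $J(S,T)$. Expanding the $B_i$ in it writes the determinant as an $\CO$-linear combination of determinants formed from $r$ distinct members. Each of these has integral entries, and has more than $r/2$ rows of valuation at least $T$. Hence
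\[
\Phi(\fp,\sigma)\le\tfrac12\,rT\log|\pi|_\fp.
\]

We insert these bounds in \eqref{product} and divide by $r$. Since $n_\fp\log|\pi|_\fp=-\log|\kappa|/[K:\BQ]$, this gives
\[
\frac{T\log|\kappa|}{2[K:\BQ]}\le1+\ell(n)\sum_un_uc_u+N\log(n+1)\ll\log n.
\]
For $C_0$ large enough this contradicts $T\ge C_0\log n$.
\end{proof}

\section{Heights and degrees of wandering points}\label{sec:one}

\subsec{Set-up}\label{subsec:setup'}
Let $f$ be as in \eqref{subsec:setup}, and let $P$ be a wandering point of degree $D$. Let $Z_k$ be the Galois orbit over $K$ of $P_k=f^k(P)$, and put $D_k=|Z_k|$. Then $Z_k=f^k(Z_0)$, so $D=D_0\ge D_1\ge\cdots$. The $Z_k$ are pairwise disjoint, because their points have the distinct heights $q^k\hh(P)$.

We fix parameters for this section and the next. Put $\Lambda=\log3D$. For a positive integer $M$, put
\[
R=4N^2q^{2M},\qquad n_*=2MDR^{N+1}.
\]
Choose a constant $c_1\ge1$ such that $C_0\log n_*\le c_1(\Lambda+M)$ for all $D$ and $M$. Now set
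\begin{equation}\label{param}
m=\big\lceil2c_1\Lambda^{1/(N+1)}\big\rceil,\qquad M=2^{N+2}(N+1)^2m^N,\qquad T=mM.
\end{equation}
Then $T\ge2c_1M$ and $T\ge m^{N+1}\ge2c_1\Lambda$, so $T\ge C_0\log n_*$. Thus Proposition \ref{prop:small} applies with this $T$ whenever $2\le n\le n_*$. Note also that
\begin{equation}\label{size}
M\ll\Lambda^{N/(N+1)}\qquad\text{and}\qquad T\le M^2.
\end{equation}

In view of \eqref{size}, the following implies Theorem \ref{thm:one}.

\begin{prop}\label{prop:one}
Put $\beta=4(N+1)T^Nq^M$. Then
\[
\hh(P)>\frac1{Mq^{M+1}\beta D}.
\]
\end{prop}

The main step is the next lemma. It says that as long as the heights along the orbit are small, the degrees must fall almost as fast as the heights rise.

\begin{lem}\label{lem:key}
Let $a\ge M$, and suppose that $MD_a\,q^{a+M}\hh(P)\le1$. Then $q^aD_a\le\beta D$.
\end{lem}

\begin{proof}
Put $S=Z_a\cup\dots\cup Z_{a+M-1}$ and $n=|S|$. Then $2\le n\le MD_a\le n_*$, and every point of $S$ has height at most $1/n$. Proposition \ref{prop:small} gives
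\begin{equation}\label{first}
n=H(S,n)\le2\mu_n(S,T).
\end{equation}
Let $Z_\infty=\tau(\overline{Z_0})$ be the norm-coherent zero-cycle with the same reduction as $Z_0$, and put $\rho=|Z_\infty|$. By \eqref{samered}, $D_k\ge\rho$ for all $k$. Since the $Z_k$ are disjoint,
\begin{equation}\label{second}
n\ge M\rho\ge4(N+1)m^N\rho.
\end{equation}

Split $Z_0$ according to ramification:
\[
Z'=\{x\in Z_0:e(x)\le q^{a-M}\},\qquad Z''=Z_0\smallsetminus Z'.
\]
Let $S'$ and $S''$ be the unions of the $f^k(Z')$ and of the $f^k(Z'')$ for $a\le k<a+M$. Then $S=S'\cup S''$.

By Proposition \ref{prop:nc}\,(iii), each point of $S'$ is congruent at level $M$ to a point of $Z_\infty$. So $\mu_n(S',M)\le\rho$ by Proposition \ref{prop:mu}\,(iii). Part (ii) of that proposition then gives
\[
\mu_n(S',T)\le(N+1)m^N\rho.
\]

For $x\in Z''$, the number $y=e(x)/q^a$ exceeds $q^{-M}$, so $\lceil y\rceil\le q^My$. We apply Proposition \ref{prop:mu}\,(iv) to each Galois orbit over $K_\fp$ in $Z''$, and add the results using (i). This gives $\mu_n(S'',1)\le q^{M-a}D$. By (ii),
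\[
\mu_n(S'',T)\le(N+1)T^Nq^{M-a}D.
\]

Combining the last two displays with \eqref{first} and \eqref{second}, we find
\[
n\le\tfrac12n+2(N+1)T^Nq^{M-a}D.
\]
Hence $D_a\le n\le\beta q^{-a}D$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:one}]
Suppose that $Mq^{M+1}\beta D\,\hh(P)\le1$. We show by induction that $q^aD_a\le\beta D$ for all $a\ge0$. For $a\le M$ this holds because $\beta\ge q^M$. Let $a>M$, and assume it for $a-1$. Then
\[
q^aD_a\le q\cdot q^{a-1}D_{a-1}\le q\beta D.
\]
So the hypothesis of Lemma \ref{lem:key} holds, and the lemma completes the induction. Since $D_a\ge1$, we reach a contradiction for large $a$.
\end{proof}

\section{Heights and dimensions of orbits}\label{sec:two}

We keep the notation of \eqref{subsec:setup'}. Let $g\ge1$ and $e$ be as in Theorem \ref{thm:two}, so that $e=\max_{x\in Z_0}e(x)$. For $0\le i\le N+1$ put
\[
a_i=\lceil\log_qe\rceil+(N+2-i)M,\qquad t_i=\big\lceil D^{1/g}\big\rceil R^{\,i}.
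\]

\begin{prop}\label{prop:two}
We have $\hh(P)>1/(2Mt_{N+1}q^{a_0})$.
\end{prop}

The denominator is $eD^{1/g}\exp(O(M))$, so by \eqref{size} this implies Theorem \ref{thm:two}. The proof has two parts. We first use norm coherence to find two iterates of $P$ which satisfy the same equations of a given degree. We then choose that degree so that the coincidence produces a periodic subvariety. All ideals and varieties in this section are over $K$.

\begin{lem}\label{lem:repeat}
Let $a$ and $s$ be positive integers, and put $n=2Ms$. Suppose that
\[
q^{a-M}\ge e,\qquad n\le n_*,\qquad nq^{a+M}\hh(P)\le1.
\]
Then $I(Z_k)_s=I(Z_l)_s$ for some $k,l$ with $a\le k<l<a+M$.
\end{lem}

\begin{proof}
Put $S=Z_a\cup\dots\cup Z_{a+M-1}$, and fix $k$ with $a\le k<a+M$. By \eqref{samered}, each $x\in S$ has the same reduction as some $z\in Z_k$. Proposition \ref{prop:nc}\,(iii) gives $x\sim_M\tau(\bar x)\sim_Mz$. Therefore
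\begin{align*}
H(S,n)&\le2\mu_n(S,mM)&&\text{by Proposition \ref{prop:small}}\\
&\le2(N+1)m^NH(Z_k,n)&&\text{by Proposition \ref{prop:mu}\,(ii), (iii)}\\
&\le\tfrac12M\,H(Z_k,Ms)&&\text{by \eqref{double} and \eqref{param}.}
\end{align*}

Suppose that the $M$ spaces $I(Z_k)_s$ are distinct. List the indices as $k_1,\dots,k_M$ so that the dimensions of these spaces are nonincreasing. For $i<j$ there is then a form $G_{ij}$ in $I(Z_{k_i})_s$ but not in $I(Z_{k_j})_s$. It vanishes at no point of $Z_{k_j}$, because $Z_{k_j}$ is a single Galois orbit.

The product $G_j=\prod_{i<j}G_{ij}$ has degree less than $Ms$. It vanishes on $Z_{k_1},\dots,Z_{k_{j-1}}$ and nowhere on $Z_{k_j}$. Let $U_j\subset K[X]_n$ be the space of forms vanishing on $Z_{k_1},\dots,Z_{k_j}$, with $U_0=K[X]_n$. Multiplication by $G_j$ embeds $(K[X]/I(Z_{k_j}))_{n-\deg G_j}$ in $U_{j-1}/U_j$. Hence
\[
H(S,n)=\sum_{j=1}^M\dim U_{j-1}/U_j\ge M\min_{a\le k<a+M}H(Z_k,Ms).
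\]
This contradicts the upper bound.
\end{proof}

\subsec{Loci defined by equations of bounded degree}
Let $Y_k(t)\subset\BP^N_K$ be the common zero locus of $I(Z_k)_t$. It contains the closed point $Z_k$, and it shrinks as $t$ grows. Let $\delta(k,t)\in\{0,\dots,N\}$ be the largest dimension of an irreducible component of $Y_k(t)$ containing $Z_k$.

If $G\in I(Z_{k+j})_t$, then $G\circ F^{(j)}\in I(Z_k)_{q^jt}$. Since $f$ is finite, it preserves dimensions of subvarieties. It follows that
\begin{equation}\label{mono}
f^j\big(Y_k(t')\big)\subset Y_{k+j}(t)\quad\text{and}\quad\delta(k,t')\le\delta(k+j,t)\qquad\text{if }t'\ge q^jt.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:two}]
Suppose that $2Mt_{N+1}q^{a_0}\hh(P)\le1$.

\smallskip\noindent\textbf{Choice of degrees.}\ By \eqref{mono}, the $N+2$ integers $\delta(a_i,t_i)$ are nonincreasing in $i$. So there is an $i\le N$ with
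\[
\delta(a_i,t_i)=\delta(a_{i+1},t_{i+1})=:\gamma.
\]
Put $a=a_{i+1}$, $t=q^Mt_i$, and $s=4N^2t$. Then $a_i=a+M$ and $t_{i+1}=q^Ms$.

Let $V$ be an irreducible component of $Y_a(q^Ms)$ of dimension $\gamma$ which contains $Z_a$. For $a\le k<a+M$ put $V_k=f^{k-a}(V)$. This is irreducible of dimension $\gamma$. By \eqref{mono},
\[
Z_k\subset V_k\subset Y_k(s)\subset Y_k(t)\qquad\text{and}\qquad\delta(k,t)\le\delta(a_i,t_i)=\gamma.
\]
Thus $V_k$ is an irreducible component of $Y_k(t)$, and
\begin{equation}\label{generic}
I(V_k)_s=I(Z_k)_s.
\end{equation}

\smallskip\noindent\textbf{Periodicity.}\ We have $q^{a-M}\ge e$, $a+M\le a_0$, and $2Ms\le2Mt_{N+1}\le n_*$. So Lemma \ref{lem:repeat} gives $a\le k<l<a+M$ with $I(Z_k)_s=I(Z_l)_s$. A form $G$ of degree $t$ vanishes on a set if and only if all of $G\cdot K[X]_{s-t}$ does. Hence $I(Z_k)_t=I(Z_l)_t$, and so $Y_k(t)=Y_l(t)$.

We claim that $V_k=V_l$. Otherwise let $W=V_k\cup V_l$, which has degree $\deg V_k+\deg V_l$. By \eqref{generic}, the ideals of $W$, $V_k$, and $V_l$ agree in degree $s$. Applying \eqref{chardin} to whichever of $V_k$ and $V_l$ has smaller degree, we get
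\[
H(W,s)\le\frac12\deg W\cdot\binom{s+\gamma}{\gamma}.
\]
On the other hand, every geometric component of $W$ is a geometric component of $Y_k(t)$, which is cut out by forms of degree $t$. So \eqref{cp} gives
\begin{align*}
H(W,s)&\ge\deg W\cdot\binom{s-Nt+\gamma}{\gamma}\\
&\ge\Big(1-\frac1{4N}\Big)^{\gamma}\deg W\cdot\binom{s+\gamma}{\gamma}\ge\frac34\deg W\cdot\binom{s+\gamma}{\gamma}.
\end{align*}
This contradiction proves the claim.

\smallskip\noindent\textbf{Conclusion.}\ We now have $f^{l-k}(V_k)=V_k$. All but finitely many points of the orbit of $P$ therefore lie in $V_k\cup\dots\cup V_{l-1}$, so $g\le\gamma$. By \eqref{generic} and \eqref{chardin},
\[
D\ge H(Z_k,s)=H(V_k,s)\ge\binom{s+g}{g}>\Big(\frac sg\Big)^g\ge t_0^{\,g}\ge D,
\]
which is absurd.
\end{proof}

\section{Norm coherence and N\'eron--Tate heights}\label{sec:ab}

\subsec{Set-up}\label{subsec:setup''}
We now pass from $\BP^N$ to other polarized varieties. Let $\CO_{(\fp)}$ be the localization at $\fp$ of the ring of integers of $K$. Let $\CX$ be a flat projective $\CO_{(\fp)}$-scheme with geometrically integral special fiber, and let $\CL$ be an ample line bundle on it. Let $q>1$ be a power of $|\kappa|$. Let $\psi$ be an endomorphism of $\CX$ over $\CO_{(\fp)}$ which satisfies $\psi^*\CL\cong\CL^{\otimes q}$ and restricts to the $q$-power Frobenius on the special fiber.

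\begin{lem}[cf.~\cite{Fak,Xie}]\label{lem:embed}
Some power of $\CL$ embeds $\CX$ in a projective space in such a way that $\psi$ extends to an endomorphism of Frobenius type at $\fp$.
\end{lem}

\begin{proof}
The hypotheses give $H^0(\CX,\CO_\CX)=\CO_{(\fp)}$. After replacing $\CL$ by a power, we may assume that it is very ample and that its section ring is generated in degree one. Let $s_0,\dots,s_N$ be a basis of $H^0(\CX,\CL)$.

On the special fiber there is a canonical isomorphism $\psi^*\CL\cong\CL^{\otimes q}$, which sends $\psi^*s$ to $s^q$. It differs from the given isomorphism by an element of $\kappa^\times$. Rescale the given one so that they agree. Then $\psi^*s_i-s_i^q$ vanishes on the special fiber. By flatness it equals $\pi G_i(s_0,\dots,s_N)$ for some form $G_i$ of degree $q$ over $\CO_{(\fp)}$.

The forms $X_i^q+\pi G_i$ have no common zero in $\BP^N$, because their reductions have none. They define the required endomorphism.
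\end{proof}

Thus Theorems \ref{thm:one} and \ref{thm:two} hold for the canonical height of every system as in \eqref{subsec:setup''}, with some exponent less than $1$ in place of $N/(N+1)$.

\subsec{Supersingular reduction}
An abelian variety over a finite field is \emph{supersingular} if it is geometrically isogenous to a product of supersingular elliptic curves. For a sufficiently divisible power $q$ of the order of the field, the $q$-power Frobenius of each such curve is multiplication by the integer $\sqrt q$. The isogeny is defined over a finite field, so the same holds for the abelian variety. The following implies Theorem \ref{thm:ab}.

\begin{cor}\label{cor}
Let $A/K$ have potentially good supersingular reduction at $\fp$, and let $\hh$ be the N\'eron--Tate height of a symmetric ample line bundle. There are constants $C$ and $\theta<1$, depending only on these data, such that every nontorsion $P\in A(\cK)$ satisfies
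\[
\hh(P)\ge\max\Big(\frac1D,\ \frac1{e\,D^{1/g}}\Big)\exp\big(-C(\log3D)^\theta\big).
\]
Here $D$ and $e$ are as in Theorem \ref{thm:two}, and $g$ is the dimension of the smallest algebraic subgroup of $A_{\cK}$ containing $P$.
\end{cor}

\begin{proof}
Replacing $K$ by a finite extension, and $\fp$ by a prime above it, increases neither $D$ nor $e$. So we may assume that $A$ extends to an abelian scheme $\CX$ over $\CO_{(\fp)}$ with supersingular special fiber. The N\'eron--Tate heights of any two symmetric ample bundles are bounded by constant multiples of each other. We may therefore use a symmetric ample bundle $\CL$ on $\CX$, or any power of it.

Choose $q=b^2$ so that $[b]$ reduces to the $q$-power Frobenius. By the theorem of the cube, $[b]^*\CL\cong\CL^{\otimes q}$. Lemma \ref{lem:embed} extends $[b]$ to an endomorphism $f$ of Frobenius type. Its canonical height restricts to the N\'eron--Tate height on $A$, and nontorsion points are wandering. By Theorems \ref{thm:one} and \ref{thm:two}, it remains to show that the closure of $\{b^kP\}$ has dimension at least $g$.

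Over $\cK$, the closures of the tails of this orbit form a decreasing sequence. They stabilize at a closed set $Y$ with $[b]Y=Y$, and $[b]$ permutes the components of $Y$. So some $b^kP$ lies on a component $V$ with $[b^r]V=V$ for some $r\ge1$. Let $G$ be the stabilizer of $V$ in $A$.

By the projection formula, $[b^{rj}]\colon V\to V$ has degree $b^{2rj\dim V}$. Its general fiber is a coset of $G\cap A[b^{rj}]$, which has at most $|\pi_0G|\,b^{2rj\dim G}$ elements. Letting $j$ grow gives $\dim G=\dim V$. Hence $V=y+G^0$ for some $y$ with $(b^r-1)y\in G^0$. A nonzero multiple of $P$ then lies in $G^0$, and so $g\le\dim V$.
\end{proof}

\begin{ex}
Let $r\ge1$, and let $w\in\BZ[x]$ have degree at most $2^r$. The hyperelliptic curve $y^2+y=x^{2^r+1}+2w(x)$ has genus $2^{r-1}$ and good reduction at $2$. Its reduction is a quotient of a Hermitian curve and is therefore supersingular. So Corollary \ref{cor} applies to its Jacobian, for every choice of $w$.
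\end{ex}

\end{document}
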